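\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\LL{\mathcal{L}}
\def\eps{\varepsilon}

\title{On negatively curved manifolds with trivial Martin boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study positive harmonic functions on complete, simply connected manifolds whose sectional curvature is bounded only from above. In every dimension $n\geq 4$ we construct such a manifold with $K\leq -1$ on which all positive harmonic functions are constant. Its Martin boundary is therefore a single point. The curvature can be made to tend to $-\infty$ at any prescribed rate. We show that trivial Martin boundary is generic among complete metrics on $\R^n$ with $K\leq -1$, for $n\geq4$. In dimension $3$ we construct examples under any negative upper curvature bound that tends to $0$, however slowly.
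\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a complete, simply connected $n$-manifold with sectional curvature $K<0$, and let $r$ be the distance to a point $o\in M$. Negative curvature is expected to produce many harmonic functions. The following questions express this expectation in decreasing order of strength.
\begin{itemize}
\item[1)] Does every continuous function on the sphere at infinity have a harmonic extension to $M$?
\item[2)] Is there a nonconstant bounded harmonic function on $M$?
\item[3)] Is there a nonconstant positive harmonic function on $M$? When $M$ has a Green function, this asks whether the Martin boundary of $M$ has more than one point.
\end{itemize}
Greene and Wu (\cite{GW}) conjectured that (2) holds if $K\leq -A/r^2$ outside a compact set, for some $A>0$. Here is part of what has been published on these questions.
\begin{itemize}
\item If $-b^2\leq K\leq -1$, then (1) holds (Anderson \cite{And}, Sullivan \cite{Sul}), and the Martin boundary is the sphere at infinity (Anderson--Schoen \cite{AS}).
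\item The lower bound can be weakened to $-Ce^{(2-\eta)r}$ for (1) (Hsu \cite{Hsu}), and to $-Ce^{(2/3-\eta)r}$ for the Martin boundary (Ji \cite{Ji}).
\item For $n=2$ no lower bound is needed (\cite{Mil}, \cite{Neel}).
\item Ancona (\cite{Anc}) and Borb\'ely (\cite{Bor}) found $3$-manifolds with $K\leq -1$ for which (1) fails. These still carry many bounded harmonic functions (\cite{Bor}, \cite{ATU}), so their Martin boundaries are large.
\end{itemize}
For bounded holomorphic functions on K\"ahler manifolds with $K\leq -1$, see \cite{OAI}.

This paper is about question (3). We show that in dimensions $n\geq 4$, no upper bound on the curvature guarantees even this much.

\bigskip
\noindent
\textbf{Positive harmonic functions.} Our main result is the following.

\begin{theorem}[Examples with trivial Martin boundary]\label{main}
Let $n\geq 4$ and let $\kappa\colon[0,\infty)\longrightarrow(0,\infty)$ be any continuous function. There is a smooth, complete metric on $\R^n$ with $K\leq-\kappa(r)$ for which every positive harmonic function is constant.
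\end{theorem}

Equivalently, the Green function satisfies $G(q,y)/G(o,y)\rightarrow 1$ as $y\rightarrow\infty$, for every point $q$. So the conclusion of the Greene--Wu conjecture fails even when ``bounded'' is weakened to ``positive'' and the curvature hypothesis is strengthened at will.

Questions (2) and (3) are of different natures. The Lie group Sol, for instance, has nonconstant positive harmonic functions but no nonconstant bounded ones. Bounded harmonic functions only see typical Brownian paths, while positive ones see events of arbitrarily small probability. For this reason the proof of Theorem \ref{main} needs upper bounds of Harnack type, in addition to a description of where most paths go.

\begin{theorem}[Examples in dimension $3$]\label{three}
Let $\kappa\colon[0,\infty)\longrightarrow(0,\infty)$ be continuous with $\kappa(r)\rightarrow 0$ as $r\rightarrow\infty$. There is a smooth, complete metric on $\R^3$ with $K\leq-\kappa(r)$ for which every positive harmonic function is constant.
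\end{theorem}

\bigskip
\noindent
\textbf{Genericity.} The construction can be started from an arbitrarily large ball in a given manifold. Let $\mathcal{M}_n$ be the space of complete metrics on $\R^n$ with $K\leq -1$, with the topology of smooth convergence on compact sets.

\begin{theorem}[Trivial Martin boundary is generic]\label{generic}
For $n\geq 4$, the metrics for which every positive harmonic function is constant form a dense $G_\delta$ subset of $\mathcal{M}_n$.
\end{theorem}

The table below places these results next to the earlier ones.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Curvature} & \textbf{Dimension} & \textbf{Martin boundary}\\
\hline
$-Ce^{(2/3-\eta)r}\leq K\leq -1$ & $n\geq 2$ & a sphere (\cite{AS}, \cite{Ji})\\
\hline
$K\leq -A/r^2$ for large $r$ & $n=2$ & a circle (\cite{Mil})\\
\hline
$K\leq-\kappa(r)$, $\kappa\rightarrow 0$ & $n=3$ & can be a point (Theorem \ref{three})\\
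\hline
$K\leq-\kappa(r)$, any $\kappa$ & $n\geq 4$ & can be a point (Theorem \ref{main})\\
\hline
\end{tabular}
\end{center}

\medskip
Our method leaves one case undecided.
\begin{question}
Must a complete, simply connected $3$-manifold with $K\leq -1$ carry a nonconstant positive harmonic function?
\end{question}

\bigskip
\noindent
\textbf{The method.} In outline, our method resembles Nguyen Phan's construction of untame, finite volume, negatively curved manifolds (\cite[Sections 3 and 6]{NP}). There, infinitely many blocks are rescaled and attached one after another along warped product necks. Since no lower curvature bound is imposed, the gluing requires only convexity of the warping function. We attach shells to a ball in a similar way, except that our rescaling expands. A neck then lets us replace the metric on the boundary sphere by a multiple of any other metric, almost without changing the integrals of positive harmonic functions. Each block contains a \emph{funnel}, which brings distant parts of the sphere together.

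Some other ingredients also have predecessors. Steering Brownian motion with a convex warping function is due to Ancona and Borb\'ely; see \cite{ATU} for the probabilistic picture. Changing the cross section of a rapidly expanding neck goes back at least to Farrell and Jones (\cite{FJ}). Benjamini and Kozma (\cite{BK}) inserted mixing layers in a tree to obtain a nonamenable Liouville graph. Trapping a point between two planar Brownian paths is a classical device, used on negatively curved surfaces in \cite{Neel}.

Section \ref{sec:necks} states the inductive step, Theorem \ref{step}, and constructs the necks. Section \ref{sec:funnel} constructs the funnel. Theorem \ref{step} is proved in Section \ref{sec:step}, and Theorems \ref{main}, \ref{three} and \ref{generic} in Section \ref{sec:proofs}.

\section{Admissible metrics and rescaled necks}\label{sec:necks}
\subsection{The inductive scheme}
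Let $n\geq 3$, let $m=n-1$, and let $S$ be the $m$-sphere. After enlarging $\kappa$, we assume that it is smooth and that $\kappa(r)\geq 1/(1+r)$. We also assume that $\kappa$ is nondecreasing if $n\geq 4$, and that it decreases to $0$ if $n=3$.

Let $B(r_0)\subset\R^n$ be the closed ball of radius $r_0$ about the origin $o$. A smooth metric on $B(r_0)$ is \emph{admissible} if it has the form $dr^2+g_r$ in polar coordinates, its sectional curvature satisfies $K<-\kappa(r)$, and the principal curvatures of the spheres about $o$ are greater than $\sqrt{\kappa(r)}$. We identify all these spheres with $S$. Harmonic functions on a closed ball are understood to be smooth up to the boundary. The harmonic measure of an interior point has a smooth, positive density on the boundary.

\begin{theorem}[The inductive step]\label{step}
There is $c=c(n)>0$ with the following property. Suppose that $B(r_0)$ has an admissible metric. Let $\mu$ be the harmonic measure of $o$, and let $N\subset\partial B(r_0)$ be open with $\mu(N)>\alpha>0$. Then the metric has an admissible extension to a ball $B(r_1)$, with $r_1\geq r_0+1$, such that every positive harmonic function $h$ on $B(r_1)$ satisfies
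\[\int_N h\,d\mu\geq c\,\alpha\, h(o).\]
\end{theorem}

\subsection{Necks}
\begin{lemma}\label{neck}
Let $dr^2+g_r$ be a smooth metric on $B(r_1)$ that is admissible on $B(r_0)$, where $r_0<r_1$. Let $\eps>0$, and let finitely many smooth signed densities $\sigma$ on $S$ be given. Let $\lambda$ be a smooth positive function such that $\lambda=1$ on $[0,r_0]$, and $\lambda'/\lambda$ is nondecreasing and equal to $D$ on $[r_0+\eta,r_1]$. If $\eta>0$ is small enough and then $D$ is large enough, the metric $dr^2+\lambda^2g_r$ is admissible on $B(r_1)$, and its positive harmonic functions satisfy
\[\Big|\int_S h(r,\cdot)\,\sigma-\int_S h(r_0,\cdot)\,\sigma\Big|\leq\eps\, h(o)\qquad(r_0\leq r\leq r_1).\]
\end{lemma}

\begin{proof}
Put $\ell=\lambda'/\lambda$. If $A$ is the shape operator of a sphere in the old metric, then the new shape operator is $A+\ell$. Identify orthonormal frames of the two metrics by scaling. Write a bivector as $\partial_r\wedge V+\beta$, with $V$ and $\beta$ tangent to the sphere. By the Riccati, Codazzi and Gauss equations, the curvature quadratic forms of the two metrics are related by
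\begin{align*}
\mathcal{R}_{\rm new}(V,\beta)=\mathcal{R}_{\rm old}(V,\lambda^{-1}\beta)&-\langle(\ell'+\ell^2+2\ell A)V,V\rangle\\
&-\langle(\Lambda^2(A+\ell)-\lambda^{-2}\Lambda^2A)\beta,\beta\rangle.
\end{align*}
If $(V,\beta)$ is decomposable, so is $(V,\lambda^{-1}\beta)$. For small $\eta$ the old metric is admissible on $B(r_0+\eta)$. There, for a decomposable unit bivector, the right hand side is less than
\[-\kappa|V|^2-\kappa\lambda^{-2}|\beta|^2-\kappa(1-\lambda^{-2})|\beta|^2=-\kappa.\]
For $r\geq r_0+\eta$ it is $-D^2+O(D)$, since $\lambda\geq 1$. The condition on $A+\ell$ is clear in both regions. So the new metric is admissible for large $D$.

For the second claim we may assume that $\sigma>0$. In this paragraph $C$ denotes constants independent of $h$ and $\lambda$. With $b=\tr A$ we have
\[h_{rr}+(b+m\ell)h_r+\lambda^{-2}\Delta_{g_r}h=0.\]
Put $I(r)=\int h\sigma$, $J(r)=\int hb\,\sigma$ and $F=I'+J$. Integrate the equation against $\sigma$, and move $\Delta_{g_r}$ onto $\sigma$. Since $h>0$, this gives
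\begin{equation}\label{ode}
F'+m\ell I'=E,\qquad |E|+|J|\leq CI.
\end{equation}
Let $U$ be the harmonic function on $B(r_0)$ whose boundary value is the density of $\sigma$ with respect to area. By Green's formula, $I'(r_0)$ is the integral of $h\,\partial_rU$ over $\partial B(r_0)$. Hence $I(r_0)+|F(r_0)|\leq Ch(o)$. Rewriting \eqref{ode} as $F'+m\ell F=m\ell J+E$ and solving for $F$, we get
\[|F(r)|\leq|F(r_0)|+C\max_{[r_0,r]}I.\]
Gronwall's inequality now gives $I+|I'|+|F|\leq Ch(o)$ on $[r_0,r_1]$. Thus $I$ varies by at most $C\eta h(o)$ on $[r_0,r_0+\eta]$. On $[r_0+\eta,r_1]$ we have $I'=(E-F')/(mD)$, so $I$ varies there by at most $Ch(o)/D$.
\end{proof}

\section{The funnel}\label{sec:funnel}
Let $T=\R^{m-1}/\Z^{m-1}$. A \emph{tube} is an embedded copy of $[-4,4]\times T$ in $S$, with coordinates $(x,y)$. Tubes exist because $T$ embeds in $\R^m$.

\begin{proposition}\label{funnel}
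Suppose that $B(r_0)$ has an admissible metric. Fix a tube, an integer $k\geq 5$, a number $\eps>0$, finitely many smooth densities $\sigma$ on $S$, and finitely many smooth functions $\xi\colon T\longrightarrow(0,2]$. Put $t=r-r_0$. There is an admissible extension of the metric to a ball $\{t\leq t_1\}$, with $t_1>6$, on which every positive harmonic function $h$ has the following properties.
\begin{itemize}
\item[a)] $\big|\int h(t,\cdot)\sigma-\int h(0,\cdot)\sigma\big|\leq\eps h(o)$ for each $\sigma$ and $0\leq t\leq 4$.
\item[b)] For each $\xi$, the function $H(t,x)=\int_Th(t,x,y)\xi(y)\,dy$ satisfies
\[H(4,x)\leq C(n)\big(H(2,x')+H(2,x'')\big)+\eps h(o)\]
whenever $1\leq x'\leq x-1/k$ and $x+1/k\leq x''\leq 2$.
\end{itemize}
\end{proposition}

Here and below, $C(n)$ denotes constants that depend only on $n$. Fix $C_0\geq 1$ such that $\sum_i|\partial_{y_i}^2\xi|\leq C_0\xi$ for each $\xi$.

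\subsection{The construction}
The parameters $D_0$, $D_1$, $\delta$, $\rho$, $D_\Psi$, $D_\Phi$ below are chosen in this order. The four $D$'s are large and $\delta$ is small.

\medskip
\noindent
\textbf{Two necks.} Let $\hat g$ be a metric on $S$ that equals $dx^2+dy^2$ on the tube. Extend the family $g_r$ smoothly so that it equals $\hat g$ for $t\geq 1$. Apply Lemma \ref{neck} on $0\leq t\leq 3$ with error $\eps/2$ and $\eta<1/2$. For $1\leq t\leq 3$ the result is
\[dt^2+a(t)^2\hat g,\]
where $p:=a'/a$ equals $D_0$ and $a(1)\geq e^{D_0/2}$. Continue this formula to $t=4$, and apply the lemma again on $3\leq t\leq 4$ with error $\eps/2$. We keep the names $a$ and $p$. Now $p$ is nondecreasing on $[1,4]$, and near $t=4$ it equals a constant $D_1$ that is as large as we like. The metric on $\{t\leq 4\}$ will not be changed again, so (a) holds.

\medskip
\noindent
\textbf{The base surface.} Let $p=D_1$ on $[4,6]$, and put
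\[\Theta=10\Big(\int_5^6a^{-2}\Big)^{-1}\geq 20D_1a(5)^2.\]
Continue $a$ to $[6,\infty)$ so that $dt^2+a^2\hat g$ stays admissible, $p\geq 4/\Theta$, and, if $n=3$, so that $p=4/\Theta$ for all large $t$.

To see that this is possible, note that admissibility means that $a'>0$, that $a''>\kappa a$, and that $a'^2-\kappa a^2$ exceeds both $0$ and the sectional curvatures of $\hat g$. For $n\geq 4$, let $p$ increase fast enough. For $n=3$, solve $p'=-\beta(t)(p^2-\kappa)$, where $\beta$ is a smooth function with compact support in $(6,\infty)$ and $0\leq\beta\leq 1/2$. Since $\kappa'\leq 0$, the function $a'^2-\kappa a^2$ is then nondecreasing, and $a''>\kappa a$. If $\beta$ were $1/2$ for all large $t$, then $p$ would tend to $0$, because $\kappa$ does. By continuity, some $\beta$ gives the final value $p=4/\Theta$.

From now on, gradients and Hessians refer to the surface $dt^2+a^2dx^2$, $t\geq 1$. Define
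\[u=\Theta\int_5^ta^{-2}-x^2,\qquad v=\log x+\frac{2(t-5)}{\Theta}\quad(x>0),\]
and $u_\infty=\Theta\int_5^\infty a^{-2}$. Convexity gives $\int_6^\infty a^{-2}\leq 1/(a(6)a'(6))$, so $10\leq u_\infty\leq 11$ once $D_1\geq 2$. In particular,
\begin{equation}\label{support}
u>0\quad\text{implies}\quad t>5\ \text{ and }\ x^2<11.
\end{equation}
Put $\LL_0=\partial_t^2+mp\,\partial_t+a^{-2}\partial_x^2$. A direct calculation gives $\langle\nabla u,\nabla v\rangle=0$ and
\begin{equation}\label{uv}
\begin{aligned}
|\nabla u|^2&=\frac{\Theta^2}{a^4}+\frac{4x^2}{a^2},&\qquad\LL_0u&=\frac{(m-2)p\Theta-2}{a^2},\\
|\nabla v|^2&=\frac{4}{\Theta^2}+\frac{1}{a^2x^2},&\LL_0v&=\frac{2mp}{\Theta}-\frac{1}{a^2x^2}.
\end{aligned}
\end{equation}
Along each level curve of $v$, the function $u$ increases with $t$ from negative values to $u_\infty$. So $(u,v)$ are orthogonal coordinates on $\{u>0,\ x>0\}$, with range $(0,u_\infty)\times\R$. Since $p\geq 4/\Theta$, we have $a\geq e^{4(t-5)/\Theta}$ for $t\geq 5$. Therefore, where $t\geq 5$ and $|v|\leq 20$,
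\begin{equation}\label{deep}
a\geq e^{2v}x^{-2},\qquad u_\infty-u=x^2+\Theta\int_t^\infty a^{-2}=x^2+O(x^4).
\end{equation}
Constants in $O(\cdot)$ may depend on the function $a$, but not on $\delta$.

\medskip
\noindent
\textbf{The tip of the funnel.} Let $u_*=u_\infty-\delta^2$. Let $v_*=0$ if $n=3$, and $v_*=3$ if $n\geq 4$. Let $P$ be the point with coordinates $(u_*,v_*)$. Define $t_1$ by $2(t_1-5)/\Theta=30-\log\delta$, and put $Q=[1,t_1]\times[-4,4]$. Set
\[X=\frac{u-u_*}{\rho|\nabla u(P)|},\qquad Y=\frac{v-v_*}{\rho|\nabla v(P)|}.\]
We choose $\rho>0$ so that the square $|X|,|Y|\leq 20$ lies in the interior of $Q$ and in $\{u>1,\ \delta/2<x<2\delta\}$, and so that on this square
\begin{equation}\label{tip}
\begin{gathered}
C(n)^{-1}\leq\rho^2|\nabla X|^2,\ \rho^2|\nabla Y|^2\leq C(n),\\
\rho^2|\LL_0X|+\rho^2|\LL_0Y|\leq C(n),\qquad \rho^2C_0a^{-2}\leq 1.
\end{gathered}
\end{equation}
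If $n\geq 4$, any sufficiently small $\rho$ will do, by \eqref{deep}. In this case we also take $\rho$ so small that the rectangle $|X|\leq 2$, $|v|\leq 3$ lies in $\{u>1,\ \delta/2<x<2\delta\}$.

If $n=3$, take $\rho=1/|\nabla v(P)|$, so that $Y=v$. Let $\delta\rightarrow 0$. Where $|v|\leq 20$ and $x\leq 2\delta$, we have $a=\text{const}\cdot e^{2v}x^{-2}$, so $|\nabla u|\sim 2x/a$ and $|\nabla v|\rightarrow 2/\Theta$. Thus $\rho\rightarrow\Theta/2$, and $|\nabla u(P)|$ has order $\delta^3$. By \eqref{deep}, $x/\delta\rightarrow 1$ uniformly on the square. By \eqref{uv},
\[\rho^2|\nabla X|^2\rightarrow e^{-4Y},\quad\rho^2|\nabla Y|^2\rightarrow 1,\quad\rho^2\LL_0X\rightarrow 0,\quad\rho^2\LL_0Y\rightarrow 4\]
uniformly there, and $a\rightarrow\infty$. So all the requirements hold for small $\delta$.

\medskip
\noindent
\textbf{The warping functions.} Choose a smooth, convex, nondecreasing function $\Phi(u)$ such that
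\begin{itemize}
\item $\Phi=1$ on $(-\infty,0]$,
\item $\Phi'/\Phi\geq D_\Phi$ on $[1,u_*]$,
\item $\Phi$ is affine on the half line $X\geq 1/2$.
\end{itemize}

If $n\geq 4$ we need a second function. Fix a smooth $\vartheta\colon\R\longrightarrow[-1,\infty)$ with bounded second derivative such that $\vartheta(s)=-\log s$ on $[1/2,2]$, $s\vartheta'(s)\geq-1$ everywhere, and $\vartheta(s)\rightarrow\infty$ as $|s|\rightarrow\infty$. Then
\[\tilde v=\frac{2(t-5)}{\Theta}+\log\delta-\vartheta(x/\delta)\]
agrees with $v$ where $\delta/2\leq x\leq 2\delta$. On $Q$,
\begin{equation}\label{support2}
\tilde v>-4\quad\text{implies}\quad t>6,\quad a\geq e^{-10}\delta^{-2}\quad\text{and}\quad x=O(\delta).
\end{equation}
Choose a smooth, convex, nondecreasing function $\Psi(v)$ that equals $1$ on $(-\infty,-4]$, satisfies $\Psi'/\Psi\geq D_\Psi$ on $[-3,3]$, and is affine on the half line $Y\geq 1/2$. If $n=3$, all terms involving $\Psi$ are to be omitted.

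We give $Q\times T$ the metric
\begin{equation}\label{metric}
dt^2+a^2dx^2+\sum_{i=1}^{m-1}f_i^2dy_i^2,
\end{equation}
where $f_1=a\Phi(u)$, $f_2=a\Psi(\tilde v)$, and $f_i=a$ for $i\geq 3$. By \eqref{support} and \eqref{support2}, it agrees with $dt^2+a^2\hat g$ for $t\leq 5$ and near $x=\pm4$. Outside the tube we keep $dt^2+a^2\hat g$. This defines a smooth metric on $\{t\leq t_1\}$.

\subsection{Curvature calculations}
Let $e_i$ be the unit vector in the direction $y_i$. The curvature operator of \eqref{metric} is block diagonal (\cite{BO}). Its blocks are
\[-\frac{a''}{a},\qquad-\frac{\Hess f_i}{f_i},\qquad-\langle\nabla\log f_i,\nabla\log f_j\rangle\quad(i\ne j).\]
They act on the $(t,x)$-plane, on the bivectors $V\wedge e_i$ with $V$ in that plane, and on $e_i\wedge e_j$, respectively.

Suppose that $f=aF(w)$, where $w=w_1(t)-w_2(x)$. In the frame $\partial_t$, $a^{-1}\partial_x$ we have
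\[\Hess f=f\begin{pmatrix}a''/a&0\\0&p^2\end{pmatrix}+\frac{F'}{a}\begin{pmatrix}(a^2w_1')'&0\\0&aa'w_1'-w_2''\end{pmatrix}+aF''dw^2.\]
For $w=u$, the diagonal entries of the second matrix are $0$ and $p\Theta-2>0$. For $w=\tilde v$, they are $4aa'/\Theta$ and $2aa'/\Theta-\delta^{-2}\vartheta''$. By \eqref{support2}, these are positive wherever $\Psi'(\tilde v)\neq 0$, if $\delta$ is small. Since $a''/a>\kappa$ and $p^2>\kappa$, we get $\Hess f_i>\kappa f_i$ for all $i$.

Next, $u_t>0$, $\tilde v_t>0$, and
\[\langle\nabla u,\nabla\tilde v\rangle=2a^{-2}\big(1+s\vartheta'(s)\big)\geq 0,\qquad s=x/\delta.\]
Hence $\langle\nabla\log f_i,\nabla\log f_j\rangle\geq p^2>\kappa$. The principal curvatures of the spheres are $p$ and $\partial_t\log f_i\geq p$. So the metric is admissible, for all $D_\Phi$ and $D_\Psi$.

\subsection{Paths through the funnel}
On functions of $(t,x)$, the Laplacian of \eqref{metric} is
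\[\LL=\LL_0+\frac{\Phi'}{\Phi}(u)\,\nabla u+\frac{\Psi'}{\Psi}(\tilde v)\,\nabla\tilde v.\]
Note that $\LL t\geq mp\geq 2p$. Let $Z$ be the diffusion with generator $\LL$, stopped on $\partial Q$. Put
\[\varrho=(X-5)^2+(Y-5)^2,\qquad\Sigma=\{\varrho\leq 1\}.\]
The drift coming from $\Phi$ carries $Z$ to the curve $u=u_*$ without changing $v$. When $n\geq 4$, the drift coming from $\Psi$ then carries it along this curve to $P$. When $n=3$, the relevant part of the curve is already short compared with the curvature scale. The next lemma makes this precise.

\begin{lemma}\label{paths}
There is $c_0=c_0(n)\in(0,1)$ such that the following holds when the parameters are chosen large or small enough, in the stated order. If $Z$ starts at $(2,x')$ with $x'\in[1,2]$, then with probability at least $c_0$ it hits $\Sigma$, and satisfies $|x-x'|<1/k$ at all earlier times at which $t\leq 4$.
\end{lemma}

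\begin{proof}
We first record an estimate that will be used twice. Consider a diffusion on $[s_0,s_1]\times[-2,2]$ with generator
\[A_1\partial_s^2+A_2\partial_w^2+b_1\partial_s+b_2\partial_w.\]
Suppose that $0<A_i\leq C$, that $b_1\geq D$, that $b_2\leq C$ where $w\geq 1$, and that $b_2\geq-C$ where $w\leq-1$. Start it in $[s_0+1,s_1]\times[-1,1]$. Its expected exit time is at most $(s_1-s_0)/D$. The function $(s_0+1-s)_+^3+(|w|-1)_+^3$ vanishes at the starting point and is at least $1$ on the three sides other than $s=s_1$. The generator applied to this function is at most $15C$. By Dynkin's formula,
\begin{equation}\label{drift}
\mathbb{P}(\text{exit through }s=s_1)\geq 1-15C(s_1-s_0)/D.
\end{equation}
We now follow $Z$ in four stages, using the strong Markov property.

\smallskip
\emph{Stage 1.} Let $v'=v(2,x')$ and $\gamma=1/(10k)$. Stop $Z$ when it leaves the region $1<t<6$, $|v-v'|<\gamma$. We may assume that $8/\Theta\leq\gamma$. Then in this region $|\log(x/x')|\leq 2\gamma$, so $|x-x'|<1/k$ and $0.9<x<2.1$.

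Here $\LL v=\LL_0v$, by orthogonality and \eqref{support2}. Since $p\leq D_1$ and $\Theta\geq 20D_1a(5)^2$, \eqref{uv} gives $\LL(v-v')^2\leq C(n)a(1)^{-2}$. The expected exit time is at most $25/2$, because $\LL(t-1)^2\geq 2$. So for large $D_0$, the probability of exit through $|v-v'|=\gamma$ is at most $1/10$. Since $t$ is a submartingale, the probability of exit through $t=1$ is at most $4/5$. Thus $Z$ exits through $t=6$ with probability at least $1/10$. At that moment $5\leq u<u_*$ and $|v|\leq 1$.

The remaining stages take place in $\{u\geq 1,\ x\geq\delta/2,\ |v|\leq 20\}$. This set lies in $\{t>5\}$ and in the interior of $Q$.

\smallskip
\emph{Stage 2.} Apply \eqref{drift} with $(s,w)=(u,v)$ on $[1,u_*]\times[-2,2]$. The coefficients $|\nabla u|^2$, $|\nabla v|^2$ and $\LL v$ do not depend on $\Phi$, while $\LL u\geq\LL_0u+D_\Phi|\nabla u|^2$. Since $D_\Phi$ is chosen last, we can make $Z$ reach $\{u=u_*,\ |v|\leq 2\}$ with probability at least $1/2$.

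\smallskip
\emph{Stage 3 (only for $n\geq 4$).} A positive, nondecreasing, affine function on $[1/2,\infty)$ has logarithmic derivative at most $2$ on $[1,\infty)$. So, whatever $D_\Phi$ and $D_\Psi$ are,
\begin{equation}\label{tail}
\partial_X\log\Phi\leq 2\ \text{ for }X\geq 1,\qquad\partial_Y\log\Psi\leq 2\ \text{ for }Y\geq 1,
\end{equation}
and both derivatives are nonnegative everywhere. Apply \eqref{drift} with $(s,w)=(v,X)$ on $[-3,3]\times[-2,2]$. Here $\tilde v=v$, so $\LL X$ does not depend on $\Psi$. By \eqref{tail}, the hypotheses on $b_2$ hold with $C$ independent of $D_\Phi$ and $D_\Psi$. Also $\LL v\geq\LL_0v+D_\Psi|\nabla v|^2$. So for large $D_\Psi$, the diffusion reaches $\{|X|\leq 2,\ Y=0\}$ with probability at least $1/2$.

\smallskip
\emph{Stage 4.} In every dimension, $Z$ is now at a point with $|X|,|Y|\leq 2$, so $\varrho\leq 98$. The first inequality in \eqref{tail} holds for $n=3$ as well. By \eqref{tip} and \eqref{tail}, on the square $|X|,|Y|\leq 20$ we have
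\begin{equation}\label{local}
\rho^2\LL=A_1\partial_X^2+A_2\partial_Y^2+b_1\partial_X+b_2\partial_Y,
\end{equation}
where $C(n)^{-1}\leq A_i\leq C(n)$ and $b_i\geq-C(n)$. Moreover $b_1\leq C(n)$ for $X\geq 1$, and $b_2\leq C(n)$ for $Y\geq 1$. It follows that $b_1(X-5)$ and $b_2(Y-5)$ are bounded above, so $\rho^2\LL\varrho\leq C(n)$. Hence $\LL e^{-L\varrho}\geq 0$ on $\{1\leq\varrho\leq 121\}$ for some $L=L(n)>0$. So $Z$ hits $\Sigma$ before $\{\varrho=121\}$ with probability at least $e^{-98L}-e^{-121L}$.
\end{proof}

\subsection{Proof of Proposition \ref{funnel}}
Only (b) remains. Integrate $\Delta h=0$ against $\xi$ over $T$. Since $f_i\geq a$, we get
\begin{equation}\label{potential}
|\LL H|\leq C_0a^{-2}H\quad\text{on }Q.
\end{equation}
To control the right hand side, put
\[\zeta(t)=\int_t^\infty(s-1)a(s)^{-2}\,ds.\]
Since $\LL t\geq 2p$, we have $\LL\zeta\leq-a^{-2}$. Since $p>\sqrt\kappa\geq(1+r)^{-1/2}$, we have $\zeta(t)\leq C(r_0)a(t)^{-2}$ for $1\leq t\leq 4$. So we can choose $D_0$ such that
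\[C_0\zeta(1)<c_0/3,\]
whatever the later parameters are. Once $D_0$ is fixed, Harnack's inequality on the ball $\{t\leq 3\}$ gives $h\leq C_1h(o)$ on $\{t=2\}$, with $C_1$ independent of the later parameters. Also $\zeta(2)\geq\int_2^3a^{-2}$. So we can choose $D_1$ such that
\begin{equation}\label{back}
2C_1\zeta(4)/\zeta(2)\leq\eps.
\end{equation}

Start $Z$ at $(2,x')$, and let $\tau_s=C_0\int_0^sa^{-2}$, the integral being taken along $Z$ until it is stopped. Then $\mathbb{E}\tau_\infty\leq C_0\zeta(1)$, so $\tau_\infty>1$ with probability less than $c_0/3$. By \eqref{potential}, $e^{-\tau_s}H(Z_s)$ is a nonnegative supermartingale. Its supremum therefore exceeds $3H(2,x')/c_0$ with probability at most $c_0/3$. Consequently some path in the event of Lemma \ref{paths} avoids both exceptional events. Along this path,
\[H\leq(3e/c_0)H(2,x').\]
There is a similar path from $(2,x'')$ to $\Sigma$.

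On $\{\varrho\leq 9\}$ all the coefficients in \eqref{local} are bounded by $C(n)$, and $|\rho^2\LL H|\leq H$ by \eqref{tip}. Harnack's inequality (\cite[Corollary 9.25]{GT}) gives $\sup_\Sigma H\leq C(n)\inf_\Sigma H$. Join the two paths inside $\Sigma$. We obtain a path in $Q$ from $(2,x')$ to $(2,x'')$ on which
\[H\leq M_1:=C(n)\big(H(2,x')+H(2,x'')\big),\]
and which avoids the ray $\{(t,x):t\leq 4\}$. Close it up by the segment $\{2\}\times[x',x'']$, on which $H\leq M_2:=2C_1h(o)$.

The resulting loop crosses the ray exactly once, so it has winding number $\pm1$ about $(4,x)$. Hence the component $U$ of its complement that contains $(4,x)$ is bounded and lies in $Q$. The function
\[W=M_1(1+2C_0\zeta)+M_2\,\zeta/\zeta(2)\]
is positive, and $W\geq H$ on $\partial U$. Since $2C_0\zeta\leq 1$, we have
\[(\LL+C_0a^{-2})W\leq 0\leq(\LL+C_0a^{-2})H.\]
By the maximum principle for $H/W$, we get $H\leq W$ on $U$. Together with \eqref{back}, this gives $H(4,x)\leq 2M_1+\eps h(o)$. \qed

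\section{Proof of Theorem \ref{step}}\label{sec:step}
\subsection{The choice of the tube}
We place the tube so that $N$ occupies a definite fraction of many short segments in the $x$ direction. Given $k$, put
\[I_j=\Big[1+\frac{j-1}{k},\,1+\frac jk\Big]\quad(1\leq j\leq k),\qquad\Omega=\Big(1+\frac2k,\,2-\frac2k\Big)\times T.\]
In the interior of each $I_j$ choose disjoint closed intervals $I_j^e$ of length $2^{-m}\alpha/k$, indexed by $e\in\{0,1\}^{m-1}$.

\begin{lemma}\label{tube}
There are a tube, an integer $k\geq 5$, and closed sets $T_e$ covering $T$, such that
\begin{itemize}
\item[i)] $\mu=\nu\,dx\,dy$ on $[1,2]\times T$, for a constant $0<\nu\leq 1$;
\item[ii)] $N$ contains $S\setminus\Omega$ and all the sets $I_j^e\times T_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Embed $[1,2]\times T$ in $S$. The complement of its interior is a proper compact subset of $S$. After applying a diffeomorphism of $S$, we may assume that this complement lies in a ball contained in $N$ of measure less than $\alpha/2$. By Moser's theorem for manifolds with boundary (\cite{Mos}, \cite{Ban}), we can reparametrize $[1,2]\times T$ so that (i) holds. Attach collars to get a tube. For large $k$, the set $S\setminus\Omega$ lies in $N$, and $N\cap\Omega$ has Lebesgue measure greater than $\alpha/2$.

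Divide $T$ into closed cubes of side $1/(2l)$. Let $T_e$ be the union of those cubes whose vector of indices is congruent to $e$ modulo $2$. The sets $I_j^e\times T_e$, for $3\leq j\leq k-2$, form a disjoint family of congruent boxes in $\Omega$, of total volume less than $\alpha/4$. For large $l$ each box has very small volume. So the open set $N\cap\Omega$ contains the same number of disjoint closed cubes of that volume.

Map each box onto one of these cubes by an affine map preserving volume and orientation. By the disc theorem, there is a compactly supported diffeomorphism of $\Omega$ that agrees with these maps near the boxes. The pullback of $dx\,dy$ differs from $dx\,dy$ by a form of integral zero, compactly supported in the complement of the boxes. That complement is connected, since $m\geq 2$. So Moser's argument corrects the diffeomorphism to a volume preserving one, without changing it on the boxes or near $\partial\Omega$. Reparametrizing the tube by this diffeomorphism preserves (i) and gives (ii). For $j\in\{1,2,k-1,k\}$ the sets $I_j^e\times T_e$ lie outside $\Omega$, so there is nothing to arrange.
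\end{proof}

\subsection{The estimate}
Since $N$ is open, there are a smooth partition of unity $\{\xi_e\}$ on $T$ and a smooth $\varphi\colon S\longrightarrow[0,1]$ supported in $N$, such that $\varphi=1$ on $S\setminus\Omega$ and on every $I_j^e\times\operatorname{supp}\xi_e$. Let $0<\eps<1$. Apply Proposition \ref{funnel} to the densities $\mu$ and $\varphi\mu$ and the functions $\xi_e+\eps$. Let $h$ be a positive harmonic function on the resulting ball, and let $H_e$ be its integral against $\xi_e+\eps$.

For $3\leq j\leq k-2$, part (b) applies to all $x\in I_j$, $x'\in I_{j-2}^e$ and $x''\in I_{j+2}^e$. Average over $x'$ and $x''$, and integrate over $x$:
\[\int_{I_j}H_e(4,x)\,dx\leq\frac{C(n)}{\alpha}\int_{I_{j-2}^e\cup I_{j+2}^e}H_e(2,x)\,dx+\frac{\eps}{k}h(o).\]
Sum over $j$ and $e$, and multiply by $\nu$. The intervals $I_j^e$ are disjoint, and each occurs at most twice on the right. On $I_j^e\times T$ we have $\xi_e\leq\varphi$. Hence
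\[\int_Sh(4,\cdot)(1-\varphi)\,d\mu\leq\int_\Omega h(4,\cdot)\,d\mu\leq\frac{C(n)}{\alpha}\Big(\int_Sh(2,\cdot)(\varphi+\eps)\,d\mu+\eps h(o)\Big).\]
By part (a), the first and last integrals can be moved to the sphere $t=0$ with errors of at most $2\eps h(o)$. On that sphere $\int h\,d\mu=h(o)$ and $\int h\varphi\,d\mu\leq\int_Nh\,d\mu$. Therefore
\[h(o)\leq\frac{C_2}{\alpha}\Big(\int_Nh\,d\mu+\eps h(o)\Big),\]
where $C_2\geq 1$ depends only on $n$. Taking $\eps=\alpha/(2C_2)$ proves the theorem with $c=1/(2C_2)$. \qed

\section{Manifolds without nonconstant positive harmonic functions}\label{sec:proofs}
\begin{proof}[Proof of Theorems \ref{main} and \ref{three}]
Let $B_1$ be any ball with an admissible metric, for example a unit ball of sufficiently negative constant curvature. Let $q_1,q_2,\ldots$ be a sequence in which every point of $\Q^n$ occurs infinitely often. We construct admissible extensions $B_1\subset B_2\subset\cdots$ by induction.

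For $q$ in the interior of $B_j$, let $\Lambda_j(q)$ be the supremum of $h(q)/h(o)$ over all positive harmonic functions $h$ on $B_j$. It is at least $1$ and is nonincreasing in $j$. It equals the maximum on $\partial B_j$ of the density $w_q$ of the harmonic measure of $q$ with respect to the harmonic measure $\mu$ of $o$.

Suppose that $q=q_j$ is interior to $B_j$ and that $\Lambda=\Lambda_j(q)>1$. Put
\[N=\Big\{w_q<\frac{1+\Lambda}{2}\Big\},\qquad\alpha=\frac{\Lambda-1}{\Lambda+1}.\]
Since $w_q>0$ and $\int w_q\,d\mu=1$, we have $\mu(N)>\alpha$. Let $B_{j+1}$ be given by Theorem \ref{step}. A positive harmonic function $h$ on $B_{j+1}$ satisfies
\[h(q)=\int_{\partial B_j}hw_q\,d\mu\leq\Lambda h(o)-\frac{\Lambda-1}{2}\int_Nh\,d\mu.\]
Hence
\begin{equation}\label{decrease}
\Lambda_{j+1}(q)\leq\Lambda-\frac{c(\Lambda-1)^2}{2(\Lambda+1)}.
\end{equation}
In all other cases, let $B_{j+1}$ be given by Theorem \ref{step} with $N=S$ and $\alpha=1/2$.

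The radii tend to infinity. So the union of the $B_j$ is $\R^n$ with a smooth, complete metric $dr^2+g_r$, in which $r$ is the distance to $o$ and $K<-\kappa(r)$. By \eqref{decrease}, $\Lambda_j(q)\rightarrow 1$ for every $q\in\Q^n$. Thus a positive harmonic function $h$ on $\R^n$ satisfies $h\leq h(o)$ on a dense set, and so everywhere. By the strong maximum principle, $h$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal{G}\subset\mathcal{M}_n$ be the set in question. Let $g\in\mathcal{M}_n$ and $0<s<1$. By the Hessian comparison theorem, every ball about $o$ for the metric $sg$ is admissible for $\kappa=1$ when written in normal coordinates. Use it as $B_1$ in the preceding proof, and transport the result back by the exponential map of $sg$. This gives a metric in $\mathcal{G}$ that equals $sg$ on the ball. Letting the radius tend to $\infty$ and $s\rightarrow 1$ shows that $\mathcal{G}$ is dense.

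For $q\in\Q^n$ and $j\geq 1$, let $\mathcal{U}_{q,j}$ consist of the metrics for which there is an open Euclidean ball containing $o$ and $q$ such that $\sup h(q)/h(o)<1+1/j$, the supremum being taken over the positive harmonic functions on that ball. By Harnack's inequality and interior estimates, positive harmonic functions with $h(o)=1$ subconverge locally when the metrics converge, and also when the balls exhaust $\R^n$. The first fact shows that $\mathcal{U}_{q,j}$ is open, and the second that it contains $\mathcal{G}$. For a metric in all the $\mathcal{U}_{q,j}$, every positive harmonic function on $\R^n$ has a maximum at $o$. So $\mathcal{G}=\bigcap_{q,j}\mathcal{U}_{q,j}$.
\end{proof}

\end{document}
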